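\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\V}{\mathbb V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fI}{\mathfrak i}
\newcommand{\hfg}{\widehat{\mathfrak g}}
\newcommand{\hfn}{\widehat{\mathfrak n}}
\newcommand{\cg}{\check{\mathfrak g}}
\newcommand{\hW}{\widehat W}
\newcommand{\CO}{\mathcal O}
\newcommand{\CA}{\mathcal A}
\newcommand{\CE}{\mathcal E}
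\newcommand{\CJ}{\mathcal J}
\newcommand{\CR}{\mathcal R}
\newcommand{\CY}{\mathcal Y}
\newcommand{\rD}{\overline\Delta}
\newcommand{\rN}{\overline\nabla}
\newcommand{\Xf}{X^{\mathrm f}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[On the Feigin--Frenkel conjecture]{On the Feigin--Frenkel conjecture and the simple characters at the critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Jordan--H\"older multiplicities of all restricted Verma modules of an untwisted affine Kac--Moody algebra at the critical level. For regular weights, integral or not, they are given by the periodic Kazhdan--Lusztig polynomials, as Feigin and Frenkel conjectured. For singular weights they are given by a parabolic version of these polynomials. We also describe the restricted modules of finite length in terms of the noncommutative Springer resolution.
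\end{abstract}

\maketitle

\section{Introduction}

The characters of the simple highest weight modules of an affine Kac--Moody algebra $\hfg$ are given by Kazhdan--Lusztig polynomials at every level but one \cite{KT}. At the remaining, critical, level the completed enveloping algebra has a large center \cite{FF}, and a different answer is expected. In this paper we compute the critical characters for all highest weights.

\subsection{The restricted Verma modules}
Let $\mu$ be a critical weight. The restricted Verma module $\rD(\mu)$ is the largest quotient of the Verma module $\Delta(\mu)$ that is killed by the central elements of non-zero degree. Its character is $e^\mu\prod_\beta(1-e^{-\beta})^{-1}$, where $\beta$ runs over the positive real roots. The matrix of multiplicities $[\rD(\nu):L(\mu)]$ is unitriangular, so it determines the characters of the simple modules $L(\mu)$.

\subsection{The Feigin--Frenkel conjecture}
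The conjecture, as formulated by Arakawa and Fiebig in \cite{AF1}, has two parts. The first is a linkage principle. The second says that for regular weights, under an additional hypothesis, the multiplicities are values of Lusztig's periodic polynomials \cite{Lus80}.

Arakawa and Fiebig computed the multiplicities in subgeneric blocks and those of anti-dominant simple modules \cite{AF1}. They then proved the linkage principle \cite{AF2}, and K\"ubel gave a second proof \cite{Kub}. For dominant integral highest weights the simple characters are known, see \cite{AM}.

The closest results beyond these are geometric and concern the regular integral infinitesimal character of $\Delta(0)$. Frenkel and Gaitsgory described such modules by $D$-modules on the affine Grassmannian and the affine flag variety \cite{FG1,FG2}, and \cite{ABBGM} links this geometry to the small quantum group. Building on \cite{FG2}, Bezrukavnikov and Lin \cite{BL} identified the Iwahori integrable modules with a fixed central character of this kind with modules over a fibre of the noncommutative Springer resolution. They deduced that the simple objects are governed by a canonical basis. We know of no written proof of the conjecture for arbitrary regular weights, and of no general formula for singular ones.

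\subsection{Our main result}
Let $\lambda$ be a critical weight that is dominant for its finite integral Weyl group $W$. Let $w_0$ be the longest element of $W$, let $\hW$ be the affinization of $W$, and let $\mathsf A_e$ be its fundamental alcove. We write $p_{\mathsf B,\mathsf A}$ for the periodic polynomials in the normalization of \cite{Soe}.

\begin{theorem}\label{thm-intro}
\begin{enumerate}
\item If $\lambda$ is regular, then for all $x\in\hW$ and all critical $\nu$ we have
$$
[\rD(\nu):L(x.\lambda)]=\sum_{y\in\hW,\ y.\lambda=\nu}p_{w_0y^{-1}\mathsf A_e,\;w_0x^{-1}\mathsf A_e}(1).
$$
\item For arbitrary $\lambda$ the same formula holds with $\hW$ replaced by its quotient by the affine Weyl group of the singular roots, and with the polynomials of Definition \ref{def-p}.
\item Every restricted Verma module has finite length.
\end{enumerate}
\end{theorem}

Part (1) is the Feigin--Frenkel conjecture. It needs no additional hypothesis, because the sum accounts for the stabilizer of $\lambda$ in $\hW$. (In \cite{AF1} the alcove attached to $y$ is written $w_0y\mathsf A_e$. The inverse is needed to match the two orders, already for $\mathfrak{sl}_2$.) Part (2) covers all the remaining weights. In Theorem \ref{thm-equiv} we lift the result to an equivalence of categories.

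\subsection{The method}
We follow the strategy of Andersen, Jantzen and Soergel \cite{AJS} that was proposed in \cite{AF1}: we glue deformed projective modules from their subgeneric localizations. The difficulty is to find a functor that controls the gluing. Our solution is to keep one central element $z$ of degree $-1$ and to kill all other generators of non-zero degree. On the resulting category the Whittaker coinvariants for the whole of $\hfn_-$ are fully faithful on modules with a Verma flag. The images of the projective modules can then be built by wall crossing, and we decompose them with the help of a positivity theorem of Bezrukavnikov and Mirkovi\'c \cite{BM}. That theorem and the subgeneric result of \cite{AF1} are the two deep results that we quote.

Several ideas come from elsewhere. Whittaker coinvariants were used as a Soergel functor by Backelin \cite{Bac}. The line in the spectrum of the center with coordinate $z$ is modelled on the connection of Frenkel and Gross \cite{FGr}. The lattices of Section \ref{sec-lat} are a variant of the filtered bimodules of Abe \cite{Abe} and of the sheaves of Fiebig and Lanini \cite{FL}. Coherent sheaves are turned into bimodules by restriction to regular elements in \cite{Dod}. Our singular polynomials are modelled on \cite{Lus97}.

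\section{The critical hyperplane}\label{sec-crit}

In this section we fix notation, define the polynomials, and state the main result in its precise form.

\subsection{Notation}
Let $\fg\supset\fb=\fh\oplus\fn$ be a simple complex Lie algebra of rank $\ell$ and Coxeter number $h$. Let $\hfg=\hfn_-\oplus\widehat\fh\oplus\hfn_+$ be its untwisted affinization, including the degree operator. The symbols $K,\delta,\rho$ and the dot action are as in \cite{AF1}, and $T$ is the functor that shifts weights by $\delta$. A weight $\mu$ is critical if $\la\mu+\rho,K\ra=0$.

Fix a critical weight $\lambda$. We denote by $R$ the set of roots $\alpha$ of $\fg$ with $\la\lambda+\rho,\alpha^\vee\ra\in\Z$, and by $R^+\supset\Pi$ its positive and simple roots. Let $W$ and $\hW$ be the Weyl groups of $R$ and of $R+\Z\delta$. The simple reflections of $\hW$ belong to $\Pi$ and to the roots $\delta-\theta$, where $\theta$ is the highest root of a component of $R$.

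We assume that $\xi=\lambda+\rho$ is dominant for $R^+$. Let $J\subset\Pi$ be the set of simple roots orthogonal to $\xi$, and $W_J$ its Weyl group. The equivalence class of $\lambda$ is $\Lambda=W.\lambda+\Z\delta$. Every critical weight lies in $W.\lambda$ for some such $\lambda$.

\subsection{Two ordered sets}
We use a free abelian group $\Gamma$ with a positive cone $\Gamma^+$ and a homomorphism $c\colon\Z R^\vee\to\Gamma$ in two versions.
\begin{itemize}
\item \emph{The fine case:} $\Gamma=\Z R^\vee/\Z J^\vee$, the map $c$ is the projection, and $\Gamma^+$ is spanned by the simple coroots.
\item \emph{The coarse case:} $\Gamma=\Z$, $\Gamma^+=\N$ and $c=\la\xi,\cdot\ra$.
\end{itemize}
In both cases put $X=W/W_J\times\Gamma$. For $x=(w,g)$ and $\beta=\alpha+n\delta$ we write $\bar x=w$, $x+g'=(w,g+g')$, $\la x,\beta^\vee\ra=\la w\xi,\alpha^\vee\ra$, and
$$
s_\beta x=(s_\alpha w,\ g-n\,c(w^{-1}\alpha^\vee)).
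$$
This defines an action of $\hW$ that commutes with $\Gamma$. The coarse set is identified with $\Lambda$ and its dot action by $(w,n)\mapsto w.\lambda+n\delta$. The fine set $\Xf$ is the quotient of $\hW$ by the affinization of $W_J$. There is an equivariant map
$$
\pi\colon\Xf\to\Lambda,\qquad (w,g)\mapsto w.\lambda+\la\xi,g\ra\delta.
$$

Let $\preceq$ be generated by the relations $x\prec x+g$ for $g\in\Gamma^+\setminus\{0\}$, and $x\prec s_\beta x$ for $\beta>0$ with $\la x,\beta^\vee\ra<0$. These relations strictly increase the associated weight and weakly increase the $\Gamma$-coordinate. So $\preceq$ is a partial order with finite intervals, and $\pi$ is strictly increasing. A subset $I\subset X$ is \emph{closed} if $x\in I$ and $x\preceq y$ imply $y\in I$.

For $\alpha\in R$, an \emph{$\alpha$-string} is an orbit of the group generated by the $s_{\alpha+n\delta}$. If $\la x,\alpha^\vee\ra=0$, the string of $x$ is a point and we put $\alpha\uparrow x=x$. Otherwise it is a chain of type $\Z$ and $\alpha\uparrow x$ denotes the successor of $x$. In that case $\alpha\uparrow(\alpha\uparrow x)=x\pm c(\bar x^{-1}\alpha^\vee)\in x+\Gamma^+$. On $\Lambda$ this is the operation $\alpha\uparrow\cdot$ of \cite{AF1}.

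\begin{lemma}\label{lem-order}
Let $s$ be a simple reflection and put $x^-=\min\{x,sx\}$.
\begin{enumerate}
\item If $x\preceq y$, then $x^-\preceq y^-$. In particular, the set $\{\succeq x^-\}$ is $s$-stable, and no element lies strictly between $x$ and $sx$.
\item If the linear part of $s$ is not $s_\alpha$, then $s$ preserves the order on $\alpha$-strings.
\item For each $x$ there are simple reflections $s_1,\dots,s_k$ and an element $x_0=(w_0,g)$ with $x_0\succ s_1x_0\succ\dots\succ s_k\cdots s_1x_0=x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The reflection $s$ permutes the positive roots other than its own. So for a generating relation $x\prec y$ either $y=sx$ or $sx\prec sy$. This gives (1) and (2).

For (3) let $x=(w,g')$. Choose a translation $t\in\hW$ that raises the $\delta$-coefficient of every root in $R^+$, and put $u=w_0tw^{-1}$. If $\beta>0$ and $\la x,\beta^\vee\ra>0$, then $u\beta>0$. Hence, when we apply a reduced expression of $u$ to $x$ letter by letter, each step goes up or is stationary. The path ends at an element $(w_0,g)$. Omit the stationary steps and reverse it.
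\end{proof}

\subsection{Periodic polynomials}
Consider formal $\Z[v^{\pm1}]$-linear combinations of symbols $m_x$, $x\in\Xf$. For a simple reflection $s$ put
$$
C_sm_x=\begin{cases}m_{sx}+v^{-1}m_x&\text{if }x\prec sx,\\ m_{sx}+vm_x&\text{if }sx\prec x,\\ (v+v^{-1})m_x&\text{if }sx=x.\end{cases}
$$
For $g\in\Gamma$ put $\mathsf E_g=\sum_{w\in W/W_J}v^{n(w)}m_{(w,g)}$, where $n(w)$ is the number of $\alpha\in R^+$ with $\la w\xi,\alpha^\vee\ra>0$. For each $x$ choose a path as in Lemma \ref{lem-order}(3) and set
$$
\mathsf N_x=C_{s_k}\cdots C_{s_1}\mathsf E_g .
$$
By Lemma \ref{lem-order}(1), $\mathsf N_x$ is $m_x$ plus a combination of the $m_y$ with $y\succ x$.

\begin{definition}\label{def-p}
Let $\mathsf P_x=\sum_{y\succeq x}p_{y,x}m_y$ be the unique element such that
\begin{enumerate}
\item $p_{x,x}=1$ and $p_{y,x}\in v\Z[v]$ for $y\succ x$,
\item $\mathsf P_x=\sum_{y\succeq x}a_y\mathsf N_y$, a possibly infinite sum, with $a_y\in\Z[v+v^{-1}]$.
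\end{enumerate}
\end{definition}

Since $\Z[v^{\pm1}]=\Z[v+v^{-1}]\oplus v\Z[v]$, the $a_y$ and $p_{y,x}$ exist, are unique, and are computed by recursion on $y$.

\begin{example}
Let $\fg=\mathfrak{sl}_3$ and let $\lambda$ be integral with $|J|=1$. Then $\Xf$ is a chain, which we label by $\Z$. The elements $F_i=m_i+vm_{i+1}+v^2m_{i+2}$ include the $\mathsf E_g$, and $C_sF_i=F_{i-1}+F_{i+1}$ if $s$ exchanges $i$ and $i-1$. Hence $\mathsf P_i=F_i$. By the theorem below, the restricted Verma modules in this block have length three.
\end{example}

\subsection{The main result}

\begin{theorem}\label{thm-main}
The polynomials $p_{y,x}$ have non-negative coefficients and do not depend on the chosen paths. For fixed $x$ almost all of them vanish. For all $x\in\Xf$ and $\nu\in\Lambda$ we have
$$
[\rD(\nu):L(\pi(x))]=\sum_{y\in\pi^{-1}(\nu)}p_{y,x}(1).
$$
\end{theorem}

In Section \ref{sec-center} we study singular vectors. Section \ref{sec-lat} introduces lattices and wall crossing, and Section \ref{sec-proj} relates them to projective modules. In Section \ref{sec-spr} we relate them to coherent sheaves. Section \ref{sec-proof} contains the proofs of Theorems \ref{thm-main} and \ref{thm-intro}.

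\section{The Feigin--Frenkel center}\label{sec-center}

The aim of this section is Theorem \ref{thm-sing}, which says that a Whittaker functional detects all singular vectors.

\subsection{Symbols}
Let $\bar p^{(1)},\dots,\bar p^{(\ell)}$ be homogeneous generators of the invariant polynomials on $\fg$, of degrees $d_i+1$. We number them so that $d_\ell+1=h$. The other degrees are then smaller than $h$. By the theorem of Feigin and Frenkel (\cite{FF}, see \cite[Section 5]{AF1}) they lift to operators $p^{(i)}_n$ of weight $n\delta$ on the critical modules, which commute with $[\hfg,\hfg]$. A module is \emph{restricted} if it is killed by all $p_n^{(i)}$ with $n\ne0$.

\begin{definition}
Put $z=p^{(\ell)}_{-1}$. A module is \emph{semi-restricted} if it is killed by all $p_n^{(i)}$ with $n\ne0$, except possibly by $z$. We denote by $\Delta^z(\mu)$ the largest semi-restricted quotient of $\Delta(\mu)$.
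\end{definition}

The space $\fI=\fn+t\fg[[t]]$ is dual to $\hfn_-$. For the PBW filtration the associated graded space of $\Delta(\mu)$ is $S(\hfn_-)=\C[\fI]$, and $\hfn_+$ acts on it by the derivations that come from its adjoint action on $\fI$. For $n>0$ the operator $p^{(i)}_n$ kills $\Delta(\mu)$. The operator $p^{(i)}_{-n}$ raises the filtration by $d_i+1$, and its symbol is multiplication by
$$
q_{i,n}(a)=\text{the coefficient of $t^n$ in }\bar p^{(i)}(a(t)).
$$

\begin{proposition}\label{prop-reg}
The $q_{i,n}$ with $1\le i\le\ell$ and $n\ge1$ form a regular sequence in $\C[\fI]$, in any order.
\end{proposition}

\begin{proof}
Let $r=\dim\fn$, and let $\fI_m\subset\fI$ be the space of polynomials of degree at most $m$. Its dimension is $r+m\dim\fg$. The $m\dim\fb$ functions $q_{i,n}$ with $1\le n\le m(d_i+1)$ cut out the set of $a\in\fI_m$ such that $a(t)$ is nilpotent for all $t$. It suffices to show that this set has dimension at most $(m+1)r$. Indeed, these homogeneous functions then form a regular sequence on $\fI_m$, and the $q_{i,n}$ with $n\le m$ involve only the coordinates of $\fI_m$.

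We use the argument of \cite{Gin} for the global nilpotent cone. Let $\mathcal F$ be the flag variety of $\fg$, and fix distinct points $t_1=0,t_2,\dots,t_{m+2}$ in $\C$. Let $Y$ be the variety of tuples $(a,\fb_1,\dots,\fb_{m+2})$, where $a\in\fg[t]$ has degree at most $m$ and nilpotent values, and $a(t_j)\in\fb_j\in\mathcal F$. The form $\omega=a(t)\,dt/\prod_j(t-t_j)$ is regular at infinity. Its residues $a_j\in T^*_{\fb_j}\mathcal F$ embed $Y$ in $(T^*\mathcal F)^{m+2}$.

A nilpotent element of a split semisimple Lie algebra in characteristic zero lies in a rational Borel subalgebra. So each component of $Y$ has a smooth dense open subset $Y^\circ$ with a morphism $\sigma\colon Y^\circ\times\mathbb P^1\to\mathcal F$ such that $a(t)\in\sigma(t)$. After shrinking $Y^\circ$, the relative position of $\sigma(t_j)$ and $\fb_j$ is constant for each $j$.

A tangent vector to $Y^\circ$ gives a vector field $\dot\sigma$ along $\sigma$, and $\la\omega,\dot\sigma\ra$ is a form on $\mathbb P^1$ with poles only at the $t_j$. Since the relative position is constant, $\dot\sigma(t_j)$ and $\dot\fb_j$ are induced by the same element of $\fg$. Hence the residue at $t_j$ is $\la a_j,\dot\fb_j\ra$. The residues add up to zero, so the Liouville form vanishes on $Y^\circ$, and $\dim Y\le(m+2)r$.

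The map $Y\to\mathcal F$ given by $\fb_1$ is equivariant for the adjoint group. So its fibre over $\fb$ has dimension at most $(m+1)r$. This fibre surjects onto the set in question.
\end{proof}

Now let $A$ be a commutative $\C$-algebra, and allow the weight $\mu$ to take values in $A$ on $\fh$. By Proposition \ref{prop-reg}, the associated graded module of $\Delta^z_A(\mu)$ is
$$
A[\fI]/(q_{i,n}\mid (i,n)\ne(\ell,1)),
$$
and $q_{\ell,1}$ is a non-zero-divisor on it. In particular, the weight spaces of $\Delta_A^z(\mu)$ and of $\rD_A(\mu)=\Delta^z_A(\mu)/z\Delta^z_A(\mu)$ are free over $A$, and $z$ is injective on $\Delta_A^z(\mu)$.

\subsection{Singular vectors}
Let $f_0,\dots,f_\ell$ be the Chevalley generators of $\hfn_-$, and let $\psi$ be the character of $\hfn_-$ with $\psi(f_i)=1$. The \emph{excess} of a monomial in root vectors of $\hfn_-$ is the height of its negative weight minus its degree. It is non-negative, and zero only for monomials in the $f_i$. The character $\psi$ of $U(\hfn_-)$ kills all monomials of positive excess.

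The excess of $q_{i,n}$ is $nh-d_i-1$, which is positive unless $(i,n)=(\ell,1)$. The function $q_{\ell,1}$ is a non-zero multiple of the monomial of weight $-\delta$ in the $f_i$, and every $f_i$ occurs in this monomial. Therefore $\psi$, viewed as a linear form on $\Delta_A(\mu)\cong U(\hfn_-)\otimes A$, factors through $\Delta^z_A(\mu)$. We rescale $z$, independently of $\mu$, so that $\psi\circ z=\psi$.

\begin{theorem}\label{thm-sing}
Let $k\supset\C$ be a field and $\mu$ a critical weight over $k$. If $m\in\Delta_k^z(\mu)$ is a non-zero weight vector with $\hfn_+m=0$, then $\psi(m)\ne0$.
\end{theorem}

\begin{proof}
Let $\bar m$ be the symbol of $m$ in the ring $B'=k[\fI]/(q_{i,n}\mid(i,n)\neq(\ell,1))$. It is $\hfn_+$-invariant and homogeneous for the excess. If its excess is zero, then $\bar m$ is a non-zero multiple of a monomial in the $f_i$, and $\psi(m)\ne0$.

Put $B=B'/(f_i-1\mid 0\le i\le\ell)$. The $f_i$ are non-zero-divisors in $B'$, because they divide $q_{\ell,1}$. Their weights form a basis of the root lattice. So the map $B'\to B$ is injective on each weight space. The excess makes $B$ a connected graded algebra, and $\hfn_+$ acts on $B$ because it kills the $f_i$. It remains to show that no non-zero element of the augmentation ideal $B_+$ is invariant.

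The ideal $B_+$ belongs to the point $a_0\in\fI$ that is the sum of the simple root vectors, normalized by $f_i(a_0)=1$. This is a regular element of $\fg((t))$, since it is regular modulo $t$. A homogeneous tangent vector to $\Spec B$ at $a_0$ is an element $a$ of principal degree $j\ge2$ that is killed by the differentials of all $\bar p^{(i)}$ at $a_0$. By Kostant's theorem \cite{Kos} we have $a=[u,a_0]$ for some $u$. We may take $u$ of principal degree $j-1$, so $u\in\hfn_+\otimes k$.

Hence there are homogeneous elements $x_\iota$ giving a basis of $B_+/B_+^2$, and derivations $\partial_\iota$ from $\hfn_+\otimes k$, such that $\partial_\iota x_{\iota'}\equiv\delta_{\iota\iota'}$ modulo $B_+$. If $b\in B_+^j\setminus B_+^{j+1}$ with $j\geq1$, then Euler's identity gives $\sum_\iota x_\iota\partial_\iota b\equiv jb$ modulo $B_+^{j+1}$. So $b$ is not invariant.
\end{proof}

\section{Lattices and wall crossing}\label{sec-lat}

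We now introduce the combinatorial category. Unless we say otherwise, $X$ is either the fine or the coarse set.

\subsection{Lattices}
Let $\ft\subset\fh^\star$ be the span of $R$. Let $S=\C[\ft]$, with the linear forms in degree $2$. Let $\fm$ be the ideal of the origin and $Q$ the field of fractions. In the following $A$ is $S$ or its localization at a prime contained in $\fm$.

A \emph{lattice} over $A$ is a finitely generated $A$-submodule $N$ that spans an $X$-graded $Q$-vector space $N_Q=\bigoplus_xN_Q^x$. Its \emph{support} is the set of $x$ with $N_Q^x\neq0$. A \emph{morphism} $N\to N'$ is an $A$-linear map whose extension sends $N_Q^x$ into $\bigoplus_{g\in\Gamma^+}(N'_Q)^{x+g}$. So morphisms see only the filtration by these subspaces. The image of an idempotent is again a lattice, since graded projective $Q[\Gamma^+]$-modules are free.

For closed $I$ we put $N_I=N\cap\bigoplus_{x\in I}N_Q^x$, which is functorial in $N$. We write $A(x)$ for $A$ placed at $x$, and $T^gN$ for $N$ with its grading translated by $g\in\Gamma$.

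A lattice over $S$ is \emph{graded} if it is a graded $S$-module and the subspaces of the filtration are spanned by homogeneous elements. Then $N\la j\ra$ denotes $N$ with all degrees raised by $j$. Grading shifts are to be ignored for ungraded lattices.

Put $Z=S\otimes_{S^W}S^{W_J}$. We let $a\otimes f$ act on $N_Q^x$ by $a\,\bar x(f)$. This embeds $Z$ in $\prod_{W/W_J}S$ as the torus equivariant cohomology of a partial flag variety. All morphisms commute with $Z$. The linear form $\zeta=(\xi,\cdot)$ lies in $S^{W_J}$, and $w\zeta-s_\alpha w\zeta$ is a non-zero multiple of $\alpha^\vee$ if $s_\alpha w\ne w$ in $W/W_J$. So the image of $Z\otimes_SA$ in these two factors is the ring
$$
D_\alpha=\{(a,b)\in A\times A\mid a\equiv b\bmod\alpha^\vee\}.
$$

Let $\fp\subset A$ be a prime of height one. If $\fp=(\alpha^\vee)$ with $\alpha\in R$, the \emph{$\fp$-strings} are the $\alpha$-strings, and $\fp\uparrow x=\alpha\uparrow x$. For the other primes of height at most one, the $\fp$-strings are the points and $\fp\uparrow x=x$. We define a lattice $D_\fp(x)$ over $A_\fp$ as follows. It is $A_\fp(x)$ if $\fp\uparrow x=x$. Otherwise it is $D_\alpha$, placed at $x$ and $\alpha\uparrow x$.

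\begin{definition}
A lattice $N$ is \emph{flagged} if it is stable under $Z$ and has the following two properties.
\begin{enumerate}
\item For each prime $\fp$ of height one, $N_\fp$ is the direct sum of its parts supported on the $\fp$-strings.
\item For some linear order on the support that refines $\preceq$, the filtration of $N$ by upper segments has free subquotients $N_{[x]}\subset N_Q^x$.
\end{enumerate}
\end{definition}

The $N_{[x]}$ do not depend on the linear order. Indeed, two such orders are related by exchanges of adjacent incomparable elements $x,y$. These lie in different $\fp$-strings for every $\fp$. So the subquotient on $\{x,y\}$ splits at every prime of height one, and as it is free, it splits.

It follows that $N_{[x]}=N_I/N_{I\setminus\{x\}}$ for every closed $I$ in which $x$ is minimal, and that $N_I$ and $N/N_I$ are flagged. We call a complex $0\to N'\to N\to N''\to0$ of flagged lattices \emph{exact} if it is exact on each $(\cdot)_{[x]}$. Equivalently, it is exact on each $(\cdot)_I$. For graded $N$ we let $r_x(N)\in\N[v^{\pm1}]$ be the graded rank of $N_{[x]}$.

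Let $E_g$ be $Z\otimes_SA$, placed on $W/W_J\times\{g\}$. Its localization at $\fp$ is a direct sum of lattices $D_\fp(x)$. The Schubert basis shows that $E_g$ is flagged, with $r_{(w,g)}(E_g)=v^{2n(w)}$. The set $I_g=W/W_J\times(g+\Gamma^+)$ is closed, and for $Z$-stable $N$ we have
\begin{equation}\label{eq-E}
\Hom(E_g,N)=N_{I_g}.
\end{equation}

\subsection{Wall crossing}
Let $s=s_{\alpha+n\delta}$ be a simple reflection. It acts on $S$ through $s_\alpha$, and we assume that $A$ is stable under it. Put $\Theta_sN=A\otimes_{A^s}N\la-1\ra$. Let ${}^sN$ be $N$ with the action of $A$ twisted by $s$. The map $a\otimes m\mapsto(am,s(a)m)$ identifies $\Theta_sN$ with
$$
\{(m,m')\in N\oplus{}^sN\mid m-m'\in\alpha^\vee N\}.
$$
We set $(\Theta_sN)_Q^x=N_Q^x\oplus{}^s(N_Q^{sx})$. Then $S^{W_J}$ acts on $\Theta_sN$ through its action on $N$.

\begin{lemma}\label{lem-theta}
\begin{enumerate}
\item The functor $\Theta_s$ is self-adjoint. The adjunction preserves degrees and is $A^s$-linear.
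\item It preserves flagged lattices and exact sequences.
\item For graded flagged $N$ we have
$$
r_x(\Theta_sN)=\begin{cases}v^{-1}(r_x(N)+r_{sx}(N))&\text{if }x\prec sx,\\ v\,(r_x(N)+r_{sx}(N))&\text{if }sx\prec x,\\ (v+v^{-1})\,r_x(N)&\text{if }sx=x.\end{cases}
$$
\end{enumerate}
\end{lemma}

\begin{proof}
The extension $A^s\subset A$ is Frobenius. So the $A$-linear maps $\Theta_sN\to N'$ and $N\to\Theta_sN'$ both correspond to $A^s$-linear maps $\phi\colon N\to N'$. Over $Q$ write $\phi=\phi_1+\phi_2$ with $\phi_1$ linear and $\phi_2$ semilinear. On either side we obtain a morphism exactly if $\phi_1$ sends $N_Q^x$ into the components $x+\Gamma^+$, and $\phi_2$ sends it into the components $sx+\Gamma^+$. This proves (1).

For $\fp\ne(\alpha^\vee)$ we have $(\Theta_sN)_\fp=N_\fp\oplus{}^s(N_{s\fp})$, and $s$ maps $s\fp$-strings to $\fp$-strings. For $\fp=(\alpha^\vee)$ we have $(\Theta_sN)_\fp=\Theta_s(N_\fp)$, and the $\fp$-strings are $s$-stable. So $\Theta_sN$ decomposes along strings.

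By Lemma \ref{lem-order}(1) we can refine $\preceq$ to a linear order in which the $s$-orbits are intervals. For $s$-stable closed $I$ we have $(\Theta_sN)_I=\Theta_s(N_I)$. Hence for (2) and (3) we may assume that $N$ is supported on one orbit. The case $sx=x$ is clear.

If $x\prec sx$, then $\Theta_sA(x)\cong\Theta_sA(sx)\cong D_\alpha\la-1\ra$. So $\Theta_sN$ is a $D_\alpha$-module that is filtered by free ones, and hence it is free. The lattice $D_\alpha$ has the subquotients $A$ at $x$ and $\alpha^\vee A$ at $sx$. This gives the flag and (3). An exact sequence of free $D_\alpha$-modules splits, so it is exact on both subquotients.
\end{proof}

We call the lattices $\Theta_{s_k}\cdots\Theta_{s_1}E_g$ the \emph{Bott--Samelson lattices}.

\begin{proposition}\label{prop-BS}
Let $N$ be a Bott--Samelson lattice over $A=S$ or $A=S_\fm$.
\begin{enumerate}
\item The functor $\Hom(N,\cdot)$ is exact on exact sequences of flagged lattices.
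\item For each prime $\fp$ of height one, $N_\fp$ is isomorphic to a direct sum of lattices $D_\fp(x)$.
\item If $A=S_\fm$, then $\Hom_A(N,A)/\Hom(N,A(y))$ is free over $A$ for each $y\in X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from \eqref{eq-E} and Lemma \ref{lem-theta}.

We prove (2) by induction, applying $\Theta_s$ with $s=s_{\alpha+n\delta}$. For $\fp\ne(\alpha^\vee)$ use $(\Theta_sN)_\fp=N_\fp\oplus{}^s(N_{s\fp})$ and Lemma \ref{lem-order}(2). Let $\fp=(\alpha^\vee)$ and $x'=\alpha\uparrow x$. If $x'=sx$, then $\Theta_sD_\fp(x)\cong D_\fp(x)^{\oplus2}$. Otherwise $sx\prec x\prec x'\prec sx'$ are consecutive in the string, and $\Theta_sD_\fp(x)$ is an extension of the quotient $D_\fp(sx)$ by $D_\fp(x')$. Any lift of the generator of $D_\fp(sx)$ defines a $D_\alpha$-linear splitting. This splitting is a morphism, because $x'\in sx+\Gamma^+$ and $sx'\in x+\Gamma^+$.

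For (3) let $U=\Hom(N,A(y))$, and let $U'\supset U$ be the module of all $(Z\otimes_SA)$-linear maps $N\to A(y)$. As a $Z$-module we have $\Theta_sE_g\cong E_g^{\oplus2}$, so $N$ is free over $Z\otimes_SA$. Hence $U'$ is a direct summand of $\Hom_A(N,A)$. Put $N'=\Theta_{s_1}\cdots\Theta_{s_k}A(y)$. By adjunction and \eqref{eq-E} we have $U'/U\cong N'/N'_{I_g}$ as modules over $A^W$. The right hand side is free over $A$, hence over $A^W$. So $U'/U$ is a maximal Cohen--Macaulay module over the regular local ring $A$, and is therefore free.
\end{proof}

\subsection{Indecomposable lattices}\label{ss-indec}
In this subsection we consider fine graded lattices over $S$. Their endomorphisms of degree zero form finite dimensional algebras, so the Krull--Schmidt theorem holds.

Let $P$ and $P'$ be direct summands of shifted Bott--Samelson lattices. By functoriality the $P_{[x]}$ are graded free, and by Proposition \ref{prop-BS}(1) every morphism $P\to P'_I/P'_{I'}$ lifts to $P'_I$ for closed sets $I'\subset I$.

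The path chosen for $x\in\Xf$ gives a Bott--Samelson lattice $N_x$. Its support has the smallest element $x$, and $(N_x)_{[x]}$ has rank one. Let $P_x$ be the indecomposable summand of $N_x$ with $x$ in its support.

Every indecomposable summand $P$ of a Bott--Samelson lattice is a shift of some $P_x$. Indeed, let $x$ be minimal in the support of $P$. Lifting a rank one summand of $P_{[x]}$ gives morphisms $P_x\la j\ra\to P\to P_x\la j\ra$ whose composition is the identity on $(\cdot)_{[x]}$. This composition is not nilpotent, so it is an automorphism.

\section{Projective objects}\label{sec-proj}

In this section all lattices are coarse, so $X=\Lambda$. We show that the Bott--Samelson lattices come from modules without extensions.

\subsection{The deformed category}
Let $A$ be the localization of $S$ at a prime contained in $\fm$, and let $k$ be its residue field. Let $\tau\colon\fh\to A$ be the tautological weight. We use the deformed category $\CO_A$ of \cite[Section 2]{AF2}, in which the weight $\mu$ stands for $\mu+\tau$. Let $\CO_A^z$ be the subcategory of semi-restricted modules whose simple subquotients have highest weights in $\Lambda$. A \emph{flag} of a module is a finite filtration with subquotients of the form $\Delta_A^z(\mu)$.

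We need the following facts from \cite[Sections 2 and 3]{AF2}. Let $\CJ$ be the set of weights below some fixed weight. The modules in $\CO_A$ with weights in $\CJ$ form a category in which each simple object $L_k(\mu)$ has a projective cover. This cover has a finite Verma flag, and it is a direct summand of the module that represents the $\mu$-weight space. Its largest semi-restricted quotient $P_A^\CJ(\mu)$ is a projective cover in the corresponding truncation of $\CO_A^z$.

The dual $\rN_A(\nu)$ of $\rD_A(\nu)$ is restricted, and $\rN_k(\nu)$ is the largest restricted submodule of the dual Verma module $\nabla_k(\nu)$. It is also the largest semi-restricted one, since $z$ kills $\nabla_k(\nu)$.

\begin{theorem}[\cite{AF1}]\label{thm-AF}
Let $A=S_\fp$ with $\fp$ of height at most one. For $\mu,\nu\in\Lambda$, the multiplicity $[\rD_k(\nu):L_k(\mu)]$ is $1$ if $\nu\in\{\mu,\fp\uparrow\mu\}$, and $0$ otherwise.
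\end{theorem}

In \cite{AF1} this is proved for generic and subgeneric weights over $\C$. The weight multiplicities of simple modules are ranks of contravariant forms. So over $k$ they are the same as at a very general point of the zero set of $\fp$, where that result applies.

The next proof adapts the proof of reciprocity in \cite{AF2}.

\begin{proposition}\label{prop-flag}
The module $P=P_A^\CJ(\mu)$ has a flag, with higher weights occurring first. For $\nu\in\CJ$ the module $\Delta^z_A(\nu)$ occurs in it $[\rD_k(\nu):L_k(\mu)]$ times. Over $Q$, the modules $\Delta_Q^z(\nu)$ are projective.
\end{proposition}

\begin{proof}
The dimension of $(P/\hfn_-P)_\nu\otimes_Ak$ is
$$
n_\nu=\dim\Hom(P,\nabla_k(\nu))=\dim\Hom(P,\rN_k(\nu))=[\rD_k(\nu):L_k(\mu)].
$$
By Nakayama's lemma, $P$ is generated over $U(\hfn_-)\otimes A$ by finitely many weight vectors, $n_\nu$ of them of weight $\nu$. Ordering them from higher to lower weights, we get a filtration of $P$ whose subquotients are quotients of the corresponding $\Delta_A^z(\nu)$.

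For $A=Q$, Theorem \ref{thm-AF} shows that $P$ is a quotient of $\Delta_Q^z(\mu)$. As $P$ also maps onto $\Delta_Q^z(\mu)$, the two are isomorphic.

In general, $\Hom(P,\rN_A(\nu))$ is a direct summand of a weight space of $\rN_A(\nu)$. So it is free of rank $n_\nu$ and commutes with base change. Hence the projective module $P\otimes Q$ is $\bigoplus_\nu\Delta^z_Q(\nu)^{\oplus n_\nu}$. Comparing characters, we see that each surjection from $\Delta_A^z(\nu)$ onto a subquotient has torsion kernel. So it is an isomorphism.
\end{proof}

\subsection{The Whittaker functor}
For $M\in\CO_A^z$ put
$$
\V M=M\Big/\sum_{u\in\hfn_-}(u-\psi(u))M.
$$
This functor is right exact and commutes with $\cdot\otimes_AF$ for every $A$-module $F$. The form $\psi$ identifies $\V\Delta_A^z(\mu)$ with $A$. Flags split over $Q$, so by induction $\V$ is exact on flags and takes modules with a flag to free $A$-modules of finite rank.

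Let $M$ have a flag. Choose a decomposition $M_Q=\bigoplus_\mu\Delta_Q^z(\mu)\otimes_QV^\mu$. Then $\V M$ is a lattice in $\bigoplus_\mu V^\mu$. By Theorems \ref{thm-sing} and \ref{thm-AF}, the space $\Hom(\Delta_Q^z(\mu),\Delta_Q^z(\nu))$ is $Qz^j$ if $\nu=\mu+j\delta$ with $j\geq0$, and zero otherwise. Moreover, $\V z=\mathrm{id}$. So over $Q$ the functor $\V$ is an equivalence between modules with a flag and lattices.

\begin{proposition}\label{prop-ff}
Let $M$ and $M'$ have flags.
\begin{enumerate}
\item For each $A$-module $F$, the functor $\V$ is injective on $\Hom(M,M'\otimes_AF)$.
\item The map $\Hom(M,M')\to\Hom(\V M,\V M')$ to the morphisms of lattices is bijective.
\end{enumerate}
\end{proposition}

\begin{proof}
In (1) we may assume that $F$ is finitely generated. Both $\Hom(M,M'\otimes F)$ and $\Hom_A(\V M,\V M'\otimes F)$ are left exact in $M$, $M'$ and $F$. So we reduce to the case that $M$ and $M'$ are of the form $\Delta^z_A(\cdot)$ and $F=A/\mathfrak q$ for a prime $\mathfrak q$. Embedding $F$ in its field of fractions, we arrive at Theorem \ref{thm-sing}.

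A morphism $\V M\to\V M'$ comes from a unique map $M\to M'\otimes Q$. The composition with $M'\otimes Q\to M'\otimes Q/A$ is killed by $\V$, so it is zero by (1). This proves (2).
\end{proof}

\begin{lemma}\label{lem-local}
Let $\fp$ have height one and $A=S_\fp$. If $\CJ$ contains $\mu$ and $\fp\uparrow\mu$, then $\V P_A^\CJ(\mu)\cong D_\fp(\mu)$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm-AF} and Proposition \ref{prop-flag}, we may assume that $\fp=(\alpha^\vee)$ and that the lattice has rank one at each of $\mu$ and $\alpha\uparrow\mu\neq\mu$. It is indecomposable by Proposition \ref{prop-ff}, and it is stable under the Casimir operator. On the component $\nu$ this operator acts by $(\nu+\rho+\tau,\nu+\rho+\tau)-(\rho,\rho)$. The two eigenvalues differ by a non-zero multiple of $\alpha^\vee$, so the lattice is a $D_\alpha$-module. Since $A$ is a discrete valuation ring, such a lattice either splits or is isomorphic to $D_\alpha$.
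\end{proof}

\subsection{Gluing}

\begin{theorem}\label{thm-glue}
Let $A=S_\fm$ and let $N$ be a Bott--Samelson lattice over $A$.
\begin{enumerate}
\item There is a module $M\in\CO_A^z$ with a flag such that $\V M\cong N$. The flag can be chosen to induce the filtration of $N$ for any given linear refinement of $\preceq$.
\item We have $\Ext^1(M,M')=0$ in $\CO_A^z$ for every $M'$ with a flag.
\end{enumerate}
\end{theorem}

\begin{proof}
In this proof $\fp$ runs over the primes of height one. Put $M_Q=\bigoplus_x\Delta_Q^z(x)\otimes N_Q^x$. By Proposition \ref{prop-BS}(2) and Lemma \ref{lem-local} there is, for each $\fp$, an $A_\fp$-form $M_\fp\subset M_Q$ with $\V M_\fp=N_\fp$ that is a direct sum of the projective modules of that lemma.

For closed $I$ let $M_Q^I$ be the quotient of $M_Q$ by the summands with $x\in I$, and let $M_\fp^I$ be the image of $M_\fp$ in it. Let $y$ be minimal in $I$ and $I'=I\setminus\{y\}$. Looking at the summands of $M_\fp$, we see that $M_\fp^I$ has a flag, that $\V M^I_\fp=(N/N_I)_\fp$, and that the kernel of $M_\fp^{I'}\to M_\fp^I$ is $\Delta^z_{A_\fp}(y)\otimes_AN_{[y]}$.

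We construct inductively an $A$-form $M^I\subset M_Q^I$ with a flag, with localizations $M_\fp^I$, and with $\V M^I=N/N_I$. We start with $M^I=0$ for $I$ containing the support. Suppose that $M^I$ is given, and put $\Delta=\Delta_A^z(y)\otimes_AN_{[y]}$. Inside
$$
M_Q^{I'}=M_Q^I\oplus(\Delta\otimes Q),
$$
the module $M_\fp^{I'}$ is the preimage of the graph of a map $\phi_\fp\colon M^I\to\Delta\otimes Q/A_\fp$. In the same way $N/N_{I'}$ is given by a map $\gamma\colon N/N_I\to N_{[y]}\otimes Q/A$, and $\V\phi_\fp$ is the image of $\gamma$ modulo $A_\fp$. By Proposition \ref{prop-ff}(1), almost all $\phi_\fp$ vanish.

As $A$ is normal, there is an exact sequence
$$
0\to Q/A\to\bigoplus_\fp Q/A_\fp\to F\to0.
$$
The map $M^I\to\Delta\otimes F$ induced by $(\phi_\fp)$ is killed by $\V$, so it is zero by Proposition \ref{prop-ff}(1). Hence $(\phi_\fp)$ comes from a map $\phi\colon M^I\to\Delta\otimes Q/A$ with $\V\phi=\gamma$. The preimage of its graph is an extension $M^{I'}$ of $M^I$ by $\Delta$ with the required properties. This proves (1).

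For (2) it suffices to split an extension $0\to\Delta_A^z(y)\to M''\to M\to0$. Choose an $A$-linear section $\sigma$ of $\V M''\to N$. Since $M_\fp$ is projective, there is for each $\fp$ a section $\sigma_\fp$ over $A_\fp$ that is a morphism of lattices. Put $U=\Hom(N,A(y))$ and $G=\Hom_A(N,A)/U$. The class of $\sigma-\sigma_\fp$ in $G\otimes Q$ does not depend on $\fp$, and it lies in every $G_\fp$. By Proposition \ref{prop-BS}(3) it lies in $G$.

After subtracting a representative of this class from $\sigma$, we have $\sigma-\sigma_\fp\in U\otimes Q$. Then $\sigma$ is a morphism of lattices, and by Proposition \ref{prop-ff}(2) it lifts to a splitting. (If $R$ is empty, then $A=Q$ and there is nothing to prove.)
\end{proof}

\section{The noncommutative Springer resolution}\label{sec-spr}

To decompose the Bott--Samelson lattices we need a result of Bezrukavnikov and Mirkovi\'c. We recall it and translate it into our setting.

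\subsection{The tilting bundle}
Let $\check G$ be the simply connected semisimple group with Cartan subalgebra $\ft$ and root system $R^\vee$, and let $\cg$ be its Lie algebra. Let $\CY\to\cg$ be the Grothendieck--Springer map. There is a natural map $\CY\to\ft$, and over the regular elements we have $\CY^{\mathrm{reg}}=\cg^{\mathrm{reg}}\times_{\ft/W}\ft$.

The extended affine braid group of $\hW$ acts on the equivariant derived category of coherent sheaves on $\CY$, by kernels over $\cg$ \cite{BR}. Over $\CY^{\mathrm{reg}}$ this action factors, up to grading shifts, through the extended affine Weyl group: $W$ acts through $\ft$, and a weight $\mu$ of $\check G$ acts by tensoring with $\CO(\mu)$.

For a simple reflection $s\in W$, the functor $\CR_s$ is push-forward to the corresponding partial Grothendieck--Springer space, followed by pull-back. Over $\CY^{\mathrm{reg}}$ it is $S\otimes_{S^s}\cdot$. Every other simple reflection $s$ of $\hW$ is conjugate in the extended braid group to one in $W$, and $\CR_s$ is defined as the conjugate functor \cite[Section 2.3]{BM}.

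\begin{theorem}[\cite{BM}]\label{thm-BM}
Let $\CE$ be a finite direct sum of objects $\CR_{s_k}\cdots\CR_{s_1}\CO_\CY$.
\begin{enumerate}
\item $\CE$ is a $\check G\times\mathbb G_m$-equivariant vector bundle, and $\CA=\End(\CE)$ is a finitely generated projective $\C[\cg]$-module.
\item Let $(e,h_e,f)$ be an $\mathfrak{sl}_2$-triple in $\cg$. Grade the fibre $\CA_e$ of $\CA$ at $e$ by the action $a\mapsto t^2\Ad(t^{-h_e})a$, with the sign for which the functions on the Slodowy slice have non-negative degrees. Then the indecomposable projective $\CA_e$-modules have graded lifts with the following property. The endomorphism algebra of their direct sum is non-negatively graded, and its part of degree zero is spanned by the identity maps.
\end{enumerate}
\end{theorem}

Part (1) is in \cite[Theorem 1.5.1, Lemma 1.5.3, Sections 2.4--2.5]{BM}, where a sufficiently large $\CE$ is shown to be a tilting generator. Part (2) is property $(\star)$ of \cite[Section 5.3]{BM}, proved there in Section 6; see also \cite[Proposition 3.1.4]{Pro}. It is stated there over the resolved Slodowy slice, and the graded Nakayama lemma translates it into the statement above.

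\subsection{From bundles to lattices}
Let $\mathfrak l\subset\cg$ be the Levi subalgebra of $J$, and let $e_\alpha$, $\alpha\in\Pi$, be the simple root vectors of $\cg$. Complete $e=\sum_{\alpha\in J}e_\alpha$ to a principal triple $(e,h_e,f)$ of $\mathfrak l$ with $h_e\in\ft$. The Kostant slice $\kappa=e+\mathfrak l^f$ maps isomorphically onto $\ft/W_J$.

In the fine and in the coarse case put $H=\Spec\C[\Gamma]\subset V=\Spec\C[\Gamma^+]$. The map $c$ defines a homomorphism from the torus $H$ to the center of the Levi subgroup of the adjoint group. In the fine case it is an isomorphism. Consider the $H$-equivariant map
$$
\Sigma=\kappa\times V\to\cg,\qquad(a,u)\mapsto a+\sum_{\alpha\in\Pi\setminus J}u^{c(\alpha^\vee)}e_\alpha .
$$
Let $h_0\in\ft$ be the element on which all simple roots of $\cg$ take the value $2$. The action $t^2\Ad(t^{-h_0})$ of $\mathbb G_m$ fixes the $e_\alpha$ and preserves $\kappa$, so it lifts to $\Sigma$.

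\begin{proposition}\label{prop-coh}
Each $\CE$ as in Theorem \ref{thm-BM} determines a graded lattice $N$ over $S$, which is the corresponding direct sum of shifts of lattices $\Theta_{s_k}\cdots\Theta_{s_1}E_0$. There is an isomorphism of $\Gamma$-graded algebras
$$
\CA\otimes_{\C[\cg]}\C[\Sigma]\cong\bigoplus_{g\in\Gamma}\Hom(N,T^gN).
$$
It is compatible with the degrees, and $u^g\in\C[\Gamma^+]$ corresponds to the identity map $N\to T^gN$.
\end{proposition}

\begin{proof}
Let $\Sigma^\circ$ be the set of $(a,u)$ such that $u\in H$ or $a$ is regular semisimple in $\cg$. Its complement has codimension at least two. It maps to $\cg^{\mathrm{reg}}$: for $u\in H$ this is Kostant's criterion \cite{Kos}, and in the other case the image is conjugate to $a$. The image of $(a,u)$ in $\ft/W$ is that of $a$. So $\CY^\circ=\CY\times_{\cg}\Sigma^\circ$ is an open subset of $\Spec Z\times V$.

Let $\mathcal G$ be an equivariant vector bundle on $\CY^{\mathrm{reg}}$, and pull it back to $\CY^\circ$. Its restriction to $u=1$ is a graded projective $Z$-module $N$. The generic points of $\Spec Z$ are indexed by $w\in W/W_J$. Over each of them the bundle is a $\Gamma$-graded projective, hence free, module over $Q[\Gamma^+]$. Choose a homogeneous basis, evaluate it at $u=1$, and place the vectors of degree $-g$ at $(w,g)$. This makes $N$ a lattice. (If the center of $\check G$ acts non-trivially on $\mathcal G$, we pass to a finite cover of $H$ and allow $g\in\Gamma\otimes\mathbb Q$.)

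A $Z$-linear map $N\to N'$ extends uniquely to an $H$-equivariant map over $\Spec Z\times H$. This map extends to $\CY^\circ$ if and only if it has no poles at the generic points of the boundary, along which $\CY^\circ$ is smooth. That is exactly the condition for being a morphism of lattices. The map $\CY\to\cg$ is finite over $\cg^{\mathrm{reg}}$, and $\CA$ is projective over $\C[\cg]$. So the endomorphism algebra of $\CE$ over $\CY^\circ$ is $\CA\otimes\C[\Sigma]$, by the codimension estimate. This gives the isomorphism.

It remains to identify $N$. The structure sheaf gives $E_0$, and for $s\in W$ the functor $\CR_s$ becomes $\Theta_s$ up to a shift. An element of $W$ twists the $S$-module structure and moves the grading by its action on $X$. The line bundle $\CO(\mu)$ is trivial at $u=1$, since $Z$ is a connected graded ring. At the generic point $w$ and $u=0$, the torus $H$ acts on its fibre by $\pm c(w^{-1}\mu)$, with a sign that is independent of $w$ and $\mu$. So $\CO(\mu)$ moves the grading by $(w,g)\mapsto(w,g+\varepsilon c(w^{-1}\mu))$ for a fixed sign $\varepsilon$.

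Thus the extended affine Weyl group acts on lattices by transport of structure along an action on $X$. Conjugation then turns the affine reflection functor of a component of $R$ into $\Theta_s$, with $s=s_{\delta-\theta}$ or $s=s_{\delta+\theta}$ depending on sign conventions. In the second case we compose $\CY\to\ft$ with the longest element of that component. This preserves $E_0$, permutes the finite simple reflections, and replaces $s_{\delta+\theta}$ by $s_{\delta-\theta}$.
\end{proof}

\subsection{Positivity}
A fine lattice becomes a coarse one by pushing its grading forward along $\pi$. This takes morphisms to morphisms and commutes with the $\Theta_s$. In Proposition \ref{prop-coh} it corresponds to pull-back along the natural map from the coarse $\Sigma$ to the fine $\Sigma$.

\begin{corollary}\label{cor-pos}
\begin{enumerate}
\item The lattices $P_x$, $x\in\Xf$, can be shifted so that all non-zero homogeneous morphisms $P_x\to P_y$ have positive degree, except for the scalars in the case $x=y$.
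\item The coarse lattice $P_x\otimes_SS_\fm$ is indecomposable.
\end{enumerate}
\end{corollary}

\begin{proof}
The group $\Gamma$ has finitely many orbits on $\Xf$. So we can choose $\CE$ such that every $P_x$ is a summand of its lattice $N$, up to a shift and a translation $T^g$. The summand is given by an idempotent $\epsilon$ in $\CA\otimes\C[\Sigma]$, for the fine $\Sigma$.

The action $t^2\Ad(t^{-h_e})$ differs from $t^2\Ad(t^{-h_0})$ by a cocharacter of $H$. So both define the same degrees on morphisms of lattices, and we may use the first one. It contracts $\Sigma$ to the point $(e,0)$, because $\mathfrak l^f$ and the $e_\alpha$ with $\alpha\notin J$ lie in $\cg^f$.

The idempotent $\epsilon$ is primitive among those of degree zero for $\Gamma\times\Z$, and the same holds for its image in $\CA_e$. An indecomposable finite dimensional graded module over a finite dimensional graded algebra is indecomposable as an ungraded module \cite{GG}. So the algebra $\epsilon\CA_e\epsilon$ is local.

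For two such idempotents, $\epsilon'(\CA\otimes\C[\Sigma])\epsilon$ is a graded free module over the positively graded ring $\C[\Sigma]$, with fibre $\epsilon'\CA_e\epsilon$. After the shifts of Theorem \ref{thm-BM}(2), it lives in non-negative degrees, and its part of degree zero is either zero or spanned by an isomorphism. For $x\ne y$ no shifts of $P_x$ and $P_y$ are isomorphic. This proves (1).

For (2) put $A=S_\fm$ and $\mathcal D=\bigoplus_j\Hom(P_x,T^jP_x)\otimes_SA$, using coarse morphisms. This is a graded algebra, finite over $A[u]$. By Proposition \ref{prop-coh},
$$
\mathcal D/(u,\fm)=\epsilon(\CA\otimes\C[\kappa])\epsilon\otimes_S\C .
$$
The ring $\C[\kappa]=S^{W_J}$ acts on this algebra through $Z/\fm Z$, so its augmentation ideal acts nilpotently. The quotient by this ideal is a quotient of $\epsilon\CA_e\epsilon$. Hence $\mathcal D/(u,\fm)$ is local. By the graded Nakayama lemma, $0$ and $1$ are the only idempotents of degree zero in $\mathcal D$.
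\end{proof}

\section{The proof of the main theorem}\label{sec-proof}

We first compute the graded ranks of the $P_x$, and then we identify the $P_x$ with projective modules.

\subsection{The characters of the indecomposable lattices}
Normalize the $P_x$ as in Corollary \ref{cor-pos}(1), and define $l(x)\in\Z$ by $(P_x)_{[x]}\cong S(x)\la l(x)\ra$. For a direct summand $N$ of a fine graded flagged lattice put
$$
[N]=\sum_yv^{-l(y)}r_y(N)\,m_y .
$$

\begin{proposition}\label{prop-char}
We have $[P_x]=\mathsf P_x$ for all $x\in\Xf$.
\end{proposition}

\begin{proof}
An element of $(P_x)_{[y]}$ defines a morphism $P_y\to(P_x)_{[y]}$, which lifts to a morphism $P_y\to P_x$. A morphism $P_x\to S(y)$ lifts to $P_y$. So Corollary \ref{cor-pos}(1) has the following two consequences.
\begin{enumerate}
\item[(a)] For $y\ne x$, the module $(P_x)_{[y]}$ vanishes in degrees $\le l(y)$. Hence $[P_x]\in m_x+\sum_{y\succ x}v\N[v]\,m_y$.
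\item[(b)] For $j\geq0$, the space of morphisms $P_x\to S(y)\la l(y)+j\ra$ of degree zero vanishes unless $y=x$ and $j=0$. In that case it has dimension one.
\end{enumerate}

\emph{Step 1. If $s$ is simple and $y=sx\succ x$, then $l(y)=l(x)+1$ and $v$ occurs in the coefficient of $m_y$ in $[P_x]$.}

Let $D=\Theta_sS(x)\la l(x)+1\ra$. This is $D_\alpha\la l(x)\ra$, placed at $x$ and $y$. The quotient map $P_x\to S(x)\la l(x)\ra$ lifts to a morphism $P_x\to D$. It sends some element $p$ of degree $l(x)$ to $(1,1)$. So its composition with the projection $D\to S(y)\la l(x)\ra$ is non-zero, and (b) gives $l(y)>l(x)$.

Let $p'=(1\otimes\zeta-\bar x(\zeta)\otimes1)p$. This element lies in $(P_x)_{\{\succ x\}}$ and has non-zero image in $D_{[y]}$. By Lemma \ref{lem-order}(1), $y$ is minimal in $\{\succ x\}$. So $p'$ defines a non-zero element of degree $l(x)+2$ in $(P_x)_{[y]}$. By (a) we get $l(x)+2>l(y)$, and both claims follow.

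Lemma \ref{lem-theta}(3) now reads $[\Theta_sN]=C_s[N]$. Moreover, for $x_0=(w_0,g)$ the indecomposable lattice $E_g\la l(x_0)\ra$ is $P_{x_0}$, and Step 1 gives $[P_{x_0}]=\mathsf E_g$.

\emph{Step 2. For all $j$, the lattices $P_y\la j\ra$ and $P_y\la-j\ra$ occur equally often in $\Theta_sP_x$.}

By (a), the only possible term of negative degree in $C_s[P_x]$ is $v^{-1}m_x$, and it is present exactly if $x\preceq sx$. So a negative shift occurs only in this case, and then only as one copy of $P_x\la-1\ra$.

Let $j>0$. By adjunction, the multiplicity of $P_y\la j\ra$ is at most the dimension of the space of morphisms $P_x\to\Theta_sS(y)\la l(y)+j\ra$ of degree zero. The target has character $v^jC_sm_y$. By (b), the space is zero unless $j=1$ and $y=x\preceq sx$, and then it has dimension at most one.

Finally, let $x\preceq sx$. Then $x$ is the smallest element in the support of $\Theta_sP_x$. So the coefficient of $m_x$ in $C_s[P_x]$ counts the shifts of $P_x$ in $\Theta_sP_x$. This coefficient contains the term $v$: directly if $sx=x$, and by Step 1 otherwise. Hence $P_x\la1\ra$ does occur, and Step 2 is proved.

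By Step 2 and induction we have $\mathsf N_x=\sum_{y\succeq x}b_{x,y}[P_y]$ with $b_{x,x}=1$ and $b_{x,y}\in\Z[v+v^{-1}]$. Inverting this unitriangular matrix, we see that $[P_x]$ has property (2) of Definition \ref{def-p}. By (a) it has property (1).
\end{proof}

\subsection{The multiplicities}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Up to a shift, $P_x$ does not depend on the chosen paths, and by Step 1 the function $l$ is determined up to a constant. So the assertions about the $p_{y,x}$ follow from Proposition \ref{prop-char}.

Let $A=S_\fm$ and $\mu=\pi(x)$. Let $M$ be the module that Theorem \ref{thm-glue} attaches to the coarse lattice $N_x\otimes A$. By Proposition \ref{prop-ff}, the summand $P_x\otimes A$ corresponds to a direct summand $M_x$ of $M$. It is indecomposable by Corollary \ref{cor-pos}(2).

Since $\pi$ is strictly increasing, $\mu$ is the smallest element in the coarse support of $N_x$, and the rank at $\mu$ is one. So the flag of $M$ ends with a surjection $M\to\Delta_A^z(\mu)$. This surjection factors through $M_x$, as one sees after applying $\V$.

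Let $\CJ$ contain the weights of $M$, and put $P=P_A^\CJ(\mu)$. By Proposition \ref{prop-flag}, the kernel of $P\to\Delta_A^z(\mu)$ has a flag. By Theorem \ref{thm-glue}(2), the map $M_x\to\Delta_A^z(\mu)$ lifts to $P$. The lift is surjective because $P$ is a projective cover, so it splits. As $M_x$ is indecomposable, we get $M_x\cong P$.

For $\nu\in\CJ\cap\Lambda$, Propositions \ref{prop-flag} and \ref{prop-char} now give
$$
[\rD(\nu):L(\mu)]=\dim_Q(\V M_x)_Q^\nu=\sum_{y\in\pi^{-1}(\nu)}p_{y,x}(1).
$$
Since $\CJ$ can be taken arbitrarily large, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-intro}]
Part (2) is Theorem \ref{thm-main}. For fixed $\mu$, only finitely many $\rD(\nu)$ have $L(\mu)$ as a subquotient. The multiplicities are invariant under simultaneous translation by $\delta$, and $\Lambda/\Z\delta$ is finite. This gives (3).

For (1) let $J=\emptyset$, so that $\Xf=\hW$. We let $s_{\alpha+n\delta}$ act as the reflection in the hyperplane $\alpha+n=0$, and we identify $m_y$ with the alcove $w_0y^{-1}\mathsf A_e$. Left multiplication by $s$ becomes crossing the $s$-wall. We have $y\prec sy$ exactly if the linear part of $w_0y^{-1}\alpha_s$ is positive, where $\alpha_s$ is the simple root of $s$. This means that the alcove of $y$ lies above its $s$-wall. More generally, $\preceq$ becomes the opposite of the periodic order.

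So the $C_s$ and the $\mathsf E_g$ become the Kazhdan--Lusztig generators and the elements $E_\gamma$ of the periodic module in \cite[Section 4]{Soe}, with $\gamma$ in the translation lattice. The submodule generated by all $E_\gamma$ carries a duality that fixes them. It has a self-dual basis $\underline P_{\mathsf A}=\sum_{\mathsf B}p_{\mathsf B,\mathsf A}\mathsf B$ that satisfies condition (1) of Definition \ref{def-p} (\cite{Lus80}, \cite[Theorem 4.3]{Soe}).

The $\mathsf N_x$ are self-dual. Hence they are unitriangular combinations of the $\underline P_{\mathsf A}$ with coefficients in $\Z[v+v^{-1}]$. Inverting, we see that the $\underline P_{\mathsf A}$ also satisfy condition (2). So they coincide with the $\mathsf P_x$, and (1) follows from Theorem \ref{thm-main}.
\end{proof}

\subsection{An equivalence of categories}
The same arguments describe the category behind the multiplicities. Let $\CE$ be as in the proof of Corollary \ref{cor-pos}, and put
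$$
\mathcal B=\CA\otimes_{\C[\cg]}\C[\kappa]\otimes_S\C .
$$
This finite dimensional algebra is $\Z$-graded by the action of the coarse torus $H$, that is, by the cocharacter $\xi$.

\begin{theorem}\label{thm-equiv}
The category of restricted modules of finite length with highest weights in $\Lambda$ is equivalent to the category of finite dimensional graded right $\mathcal B$-modules. The functor $T$ corresponds to a shift of the grading by one.
\end{theorem}

\begin{proof}
Let $M\in\CO_{S_\fm}^z$ be the module attached to the coarse lattice of $\CE$. It is a direct sum of modules $M_x$, so it is projective in every sufficiently large truncation. Hence $\overline M=M/(z,\fm)M$ is projective among the restricted modules over $\C$. It has finite length by Theorem \ref{thm-intro}(3). By the choice of $\CE$, each $L(\mu)$ with $\mu\in\Lambda$ is a quotient of some $T^j\overline M$.

Since $M$ is projective, Propositions \ref{prop-ff} and \ref{prop-coh} give
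$$
\bigoplus_j\Hom(\overline M,T^j\overline M)=\Big(\bigoplus_j\Hom(M,T^jM)\Big)\Big/(z,\fm)=\mathcal B .
$$
So $\bigoplus_j\Hom(\overline M,T^j\,\cdot\,)$ is the required equivalence.
\end{proof}

\begin{thebibliography}{ABBGM}

\bibitem[Abe]{Abe} N.~Abe, \emph{A Hecke action on $G_1T$-modules}, J. Inst. Math. Jussieu 23 (2024).

\bibitem[AJS]{AJS} H.~H.~Andersen, J.~C.~Jantzen, W.~Soergel, \emph{Representations of quantum groups at a $p$th root of unity and of semisimple groups in characteristic $p$: independence of $p$}, Ast\'erisque 220 (1994).

\bibitem[AF1]{AF1} T.~Arakawa, P.~Fiebig, \emph{On the restricted Verma modules at the critical level}, Trans. Amer. Math. Soc. 364 (2012), 4683--4712.

\bibitem[AF2]{AF2} T.~Arakawa, P.~Fiebig, \emph{The linkage principle for restricted critical level representations of affine Kac--Moody algebras}, Compos. Math. 148 (2012), arXiv:0909.4214.

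\bibitem[AM]{AM} T.~Arakawa, F.~Malikov, \emph{A chiral Borel--Weil--Bott theorem}, Adv. Math. 229 (2012).

\bibitem[ABBGM]{ABBGM} S.~Arkhipov, R.~Bezrukavnikov, A.~Braverman, D.~Gaitsgory, I.~Mirkovi\'c, \emph{Modules over the small quantum group and semi-infinite flag manifold}, Transform. Groups 10 (2005).

\bibitem[Bac]{Bac} E.~Backelin, \emph{Representation of the category $\CO$ in Whittaker categories}, Int. Math. Res. Not. (1997).

\bibitem[BL]{BL} R.~Bezrukavnikov, Q.~Lin, \emph{Highest weight modules at the critical level and noncommutative Springer resolution}, Contemp. Math. 565 (2012), arXiv:1108.1906.

\bibitem[BM]{BM} R.~Bezrukavnikov, I.~Mirkovi\'c, \emph{Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution}, Ann. of Math. 178 (2013), 835--919.

\bibitem[BR]{BR} R.~Bezrukavnikov, S.~Riche, \emph{Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

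\bibitem[Dod]{Dod} C.~Dodd, \emph{Equivariant coherent sheaves, Soergel bimodules, and categorification of affine Hecke algebras}, arXiv:1108.4028.

\bibitem[FF]{FF} B.~Feigin, E.~Frenkel, \emph{Affine Kac--Moody algebras at the critical level and Gelfand--Dikii algebras}, Internat. J. Modern Phys. A 7, Suppl. 1A (1992).

\bibitem[FL]{FL} P.~Fiebig, M.~Lanini, \emph{Sheaves on the alcoves and modular representations I}, Transform. Groups 25 (2020).

\bibitem[FG1]{FG1} E.~Frenkel, D.~Gaitsgory, \emph{Localization of $\hfg$-modules on the affine Grassmannian}, Ann. of Math. 170 (2009).

\bibitem[FG2]{FG2} E.~Frenkel, D.~Gaitsgory, \emph{$D$-modules on the affine flag variety and representations of affine Kac--Moody algebras}, Represent. Theory 13 (2009).

\bibitem[FGr]{FGr} E.~Frenkel, B.~Gross, \emph{A rigid irregular connection on the projective line}, Ann. of Math. 170 (2009).

\bibitem[Gin]{Gin} V.~Ginzburg, \emph{The global nilpotent variety is Lagrangian}, Duke Math. J. 109 (2001).

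\bibitem[GG]{GG} R.~Gordon, E.~L.~Green, \emph{Graded Artin algebras}, J. Algebra 76 (1982).

\bibitem[KT]{KT} M.~Kashiwara, T.~Tanisaki, \emph{Characters of irreducible modules with non-critical highest weights over affine Lie algebras}, in: Representations and quantizations (Shanghai, 1998), China High. Educ. Press, 2000.

\bibitem[Kos]{Kos} B.~Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. 85 (1963).

\bibitem[K\"ub]{Kub} J.~K\"ubel, \emph{A Jantzen sum formula for restricted Verma modules over affine Kac--Moody algebras at the critical level}, Pacific J. Math. 269 (2014).

\bibitem[Lus80]{Lus80} G.~Lusztig, \emph{Hecke algebras and Jantzen's generic decomposition patterns}, Adv. Math. 37 (1980).

\bibitem[Lus97]{Lus97} G.~Lusztig, \emph{Periodic $W$-graphs}, Represent. Theory 1 (1997).

\bibitem[Pro]{Pro} O.~Y.~Propp, \emph{Cohomological boundedness of twisted coherent Springer sheaves}, arXiv:2602.17927.

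\bibitem[Soe]{Soe} W.~Soergel, \emph{Kazhdan--Lusztig polynomials and a combinatoric for tilting modules}, Represent. Theory 1 (1997).

\end{thebibliography}

\end{document}
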